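\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[bookmarksnumbered]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cla}[theorem]{Claim}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\ba}{\bar a}

\title{Power-law localization of the Manhattan pinball at every density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A ray of light follows the one-way streets of the Manhattan lattice and turns at mirrors, which occupy the vertices independently with probability $p$. We prove that for every $0<p<1$ the ray reaches distance $n$ with probability at most $Cn^{-c}$. We also prove that the model has no metallic phase: the mean number of rays crossing an annulus of fixed shape is bounded uniformly in its size. The main step is a weak localization estimate, which shows that a large conductance must decrease with the scale.
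\end{abstract}

\section{Introduction}
The Manhattan pinball is the classical counterpart of a quantum network model in symmetry class C (see \cite{BCC,BOC,Cardy,Spencer}). We take the square lattice with vertex set $(\Z+\frac12)^2$. Its horizontal lines are oriented alternately, and so are its vertical lines, in such a way that the four edges around the origin form a directed cycle. Let $(\xi_v)$ be independent Bernoulli variables with parameter $p$, indexed by the vertices. A ray moves along the directed edges. It turns at $v$ if $\xi_v=1$ and goes straight otherwise. Each edge has one successor and one predecessor, so a bounded trajectory is closed. We write $B(z,s)=z+[-s,s]^2$ and locate each edge at its midpoint.

\begin{defn}
A \emph{piece} is an arc of a trajectory between the midpoints of two edges. A \emph{strand} of a region $U$ is a piece that starts on an edge entering $U$ and ends on the first later edge leaving $U$. We denote by $N(z;r,R)$ the number of strands of the annulus $B(z,R)\setminus B(z,r)$ that go from its outer boundary to its inner boundary.
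\end{defn}

As many edges enter a box as leave it, so the number of outward crossings is also $N(z;r,R)$. We prove two theorems.

\begin{theorem}\label{thm:main}
For every $0<p<1$ there are $c,C>0$ such that, for all integers $1\le r<R$,
\[
\Prob_p[N(0;r,R)>0]\le C(r/R)^{c}.
\]
In particular, the trajectory through a given edge reaches distance $n$ with probability at most $Cn^{-c}$, and almost surely all trajectories are closed.
\end{theorem}

\begin{theorem}\label{thm:cond}
For every $0<p<1$ we have $\sup_{s\ge1}\E_p N(0;s,2s)<\infty$.
\end{theorem}

The mean number of crossing trajectories is proportional to the mean conductance of the quantum network \cite{BCC}. Theorem \ref{thm:cond} therefore excludes a metallic phase, as the scaling theory of localization predicts \cite{AALR,BOC}. It implies the upper bound in Ohm's law: a rectangle of length $L$ and width $W\ge L$ is crossed on average by at most $CW/L$ strands. In the unoriented Lorentz mirror model, by contrast, the conductance is expected to diverge \cite{NSSO}.

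For $p\ge\frac12$, both theorems follow from bond percolation. Li \cite{Li} proved exponential decay for $p>\frac12-\varepsilon_0$. The recent account \cite{GH} lists no planar result for smaller $p$, and results on cylinders are in \cite{LiCyl,Ryan}. Exponential decay is conjectured for all $p>0$ \cite{BOC}, and we do not prove it. The properties of the model that we use are shared by the interfaces of critical bond percolation, for which a power law is the truth. Our constants depend on $p$ and are not explicit.

The proof goes as follows. Given the set of edges used by a family of pieces, the endpoint of each piece has the law of the endpoint of a Markov chain (Section \ref{sec:re}). When an annulus has many crossings, planarity gives this chain a Harnack inequality (Section \ref{sec:good}). We then show that the conductance at larger scales equals a fixed number minus the contribution of the closed loops, up to a smaller error (Section \ref{sec:wl}). Hence it cannot reach new large records, which gives Theorem \ref{thm:cond} (Section \ref{sec:cond}). Finally, if Theorem \ref{thm:main} failed, a bounded number of rays would fill space, and this contradicts an inequality for decision trees (Section \ref{sec:main}).

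Several tools have precedents. The Markov representation is related to the BEST theorem. For the interchange process it is \cite[Lemma 2.3]{Klippel}, where it is credited to earlier work on the Heisenberg ferromagnet. We need a version that also controls the path. Lemma \ref{lem:conc} is an adaptive form of Finner's inequality \cite{Finner}, and its entropy proof is related to that of \cite[Lemma 2.1]{Klippel}. Lemma \ref{lem:three} is in the spirit of \cite{GZ}. A mean squared displacement similar to our $q$ is followed across scales in \cite{OpenAI} for the Anderson model, using a reversibility that is absent here. Deriving a planar Harnack inequality from crossing paths and the maximum principle is a classical idea.

\section{Rerouting}\label{sec:re}
We fix $p$ and put $p_*=\min(p,1-p)$. Constants $c,C$ may depend on $p$. A \emph{scale} is a number $2^j$ with $j\ge1$. Distances and diameters refer to the supremum norm, and $|\cdot|$ is the Euclidean norm. The law of the trajectories is invariant under translations by $2\Z^2$ and under the rotation by $\pi/2$. It is also invariant under the reflection $(x,y)\mapsto(-x,y)$ combined with time reversal.

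Two pieces \emph{overlap} if they share an arc of positive length. Non-overlapping pieces pass through each vertex at most twice in total. A \emph{decision tree} reads some of the $\xi_v$, choosing each vertex according to the values read before. Following a strand from a given edge is an example. The next two lemmas concern trees on finitely many variables and are proved in Appendix \ref{app}.

\begin{lemma}\label{lem:conc}
Suppose that in every configuration each vertex is read by at most four of the trees $T_i$, and let $\varphi_i$ be determined by $T_i$. Then, for some $\kappa=\kappa(p)$,
\[
\log\E e^{\sum_i\varphi_i}\le\kappa^{-1}\sum_i\log\E e^{\kappa\varphi_i}.
\]
Hence $\Var\sum\varphi_i\le\kappa\sum\Var\varphi_i$. If the $\varphi_i$ are indicators whose sum $N$ has mean $\mu$, then $\Prob[N\le\mu/2]\le e^{-c\mu}$, and $\Prob[N\ge t]\le e^{-ct}$ for $t\ge2\mu$.
\end{lemma}

\begin{lemma}\label{lem:three}
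If no vertex is ever read by all three of $T_1,T_2,T_3$, then every $Y\in L^2$ satisfies $\|Y-\E Y\|_2\le4\max_i\|Y-\E[Y\mid T_i]\|_2$.
\end{lemma}

A strand counted by $N(z;s,2s)$ is called a \emph{passage} of the annulus $A(z,s)=B(z,2s)\setminus B(z,s)$. For a scale $s$ we set
\[
a(s)=\E N(0;s,2s),\qquad \ba(s)=\max_{t\le s}\,(t/s)^{1/2}a(t),\qquad
q(s)=\frac1{s^2}\,\E\sum_{\gamma}|\mathrm{end}(\gamma)-\mathrm{start}(\gamma)|^2,
\]
where $t$ runs over scales and $\gamma$ over the strands of $[0,s]^2$. We often use the following \emph{covering argument}. A piece of diameter more than $4t$ that meets $B(z,t)$ crosses $A(z,t)$. So a family of non-overlapping such pieces, each meeting one of $n$ given boxes $B(z,t)$ with $z\in2\Z^2$, has mean size at most $2n\,a(t)$.

\begin{lemma}\label{lem:aq}
We have $a(2s)\le Ca(s)$ and $c\,a(s)\le q(s)\le C\sum_{t\le s}(t/s)a(t)\le C\ba(s)$.
\end{lemma}
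\begin{proof}
The upper bounds follow from the covering argument, since the boundary of $[0,s]^2$ is covered by $Cs/t$ boxes of radius $t$. For the lower bound, consider a passage that starts on the left side of $B(0,2s)$. It reaches the line $x=-s$ before returning to $x=-2s$. Take a square of side $s$ whose left side has the starting point in its middle half. The passage leaves this square through another side, at distance at least $s/4$. A bounded number of squares suffices for all passages.
\end{proof}

\begin{defn}
Let $\Gamma$ be a finite random family of non-overlapping pieces. Their first edges are the \emph{sources} and their last edges are the \emph{sinks}; an edge that is both is counted as two edges. Let $V$ be a set of vertices through which $\Gamma$ passes twice. Unless we say otherwise, $V$ contains all such vertices. The \emph{trace} $\cT$ consists of $V$, the edge set of $\Gamma$, the sources, the sinks, and $\xi$ outside $V$. We call $\Gamma$ \emph{reroutable} if $\cT$ is unchanged by each modification of $\xi$ on $V$ after which every edge of $\Gamma$ still leads to a sink.
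\end{defn}

Pieces that start from given edges and stop on first reaching a given set of edges are reroutable. For a reroutable family, the law of $\xi|_V$ given $\cT$ is the product law conditioned on every edge leading to a sink.

The \emph{walk} is the following Markov chain on the edges of $\Gamma$. At each visit to a vertex of $V$ it turns with probability $p$, independently of the past. At other vertices it follows $\xi$. It stops at the sinks, which it reaches almost surely. The \emph{flux} of a property is the sum over the sources of the probability that the walk from that source has the property.

\begin{lemma}\label{lem:walk}
Let $\Gamma$ be reroutable and condition on $\cT$. The piece of $\Gamma$ and the walk that start from a given source can be coupled so that they end at the same sink and the loop erasure of the walk is contained in the piece.
\end{lemma}
\begin{proof}
Let each edge other than a sink choose a successor independently, with the transition probabilities of the walk, and condition on there being no cycle. By Wilson's theorem \cite{Wilson}, the path from the source has the law of the loop-erased walk. We now replace, one $v\in V$ at a time, the two independent choices at $v$ by the pairing given by $\xi_v$. It suffices to show that each replacement preserves the probability of having no cycle, given all other choices, and can only enlarge the path without changing its sink.

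Fix all other choices and assume that they contain no cycle. Follow the two edges leaving $v$ until they reach a sink or return to $v$. If both reach sinks, there is no constraint, the path uses $v$ at most once, and its law is unchanged. If both return, there is a cycle in either model. Otherwise one edge $f$ leads to a sink and the other returns along an edge $e$. In both models there is no cycle exactly when $e$ is followed by $f$, and this has the same probability in both. A path that arrives along the other incoming edge must now go around the loop before taking $f$, whereas before it could also take $f$ directly.
\end{proof}

We record two facts about a function $u$ that is harmonic for the walk. By the maximum principle, each edge $e$ is joined to a sink by a path of the walk on which $u\ge u(e)$, and by one on which $u\le u(e)$. Also, if $u\ge0$ and $V$ contains all vertices passed twice, then
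\begin{equation}\label{eq:vertex}
u(e')\ge p_*u(e)\qquad\text{whenever $\Gamma$ enters the same vertex along $e$ and $e'$.}
\end{equation}

\section{Scales with many crossings}\label{sec:good}
\begin{defn}
A scale $s$ is \emph{$(G,K)$-good} if $a(s)\ge G/K$ and $\ba(s)\le KG$.
\end{defn}
In this section constants may depend on $K$, and $G$ is large in terms of all fixed parameters. Since $a(s)\le Cs$, good scales are then large. By Lemma \ref{lem:aq}, if $s$ is good then so is $s/2$, with $CK$ in place of $K$.

\begin{lemma}\label{lem:tube}
Let $s$ be good and let $h=2^{-j}s$ with $j\ge4$ fixed. A rectangle of length $s/16$ and width $h$, with corners in $2\Z^2$, is crossed lengthwise in each direction by at least $c_jG$ strands on average.
\end{lemma}
\begin{proof}
Suppose that this mean is $o(G)$ along a sequence with $G\to\infty$. By symmetry this holds for all four directions.

\emph{Step 1: strands with a horizontal displacement.} On average at least $G/(4K)$ strands cross $[0,s]\times[0,4s]$ from left to right. For such a strand, list the successive lines $y\in\frac h2\Z$ that it visits, merging consecutive repetitions. Let $n$ be the length of the list. By the covering argument the sum of $n$ over the strands has mean $O(G)$. Hence on average $cG$ of them have $n\le n_0$, where $n_0$ is a constant.

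Let $\alpha_i$ and $\delta_i$ be the abscissas of the first and last points of the $i$th visit. The parts before the second visit and after the start of the last visit lie in strips of height $h$. By assumption, both have horizontal extent less than $s/4$, apart from $o(G)$ strands on average. So $\alpha_n-\alpha_2\ge s/2$. Now
\[
\alpha_{i+2}-\alpha_{i+1}=(\alpha_{i+2}-\delta_i)-(\alpha_{i+1}-\delta_i).
\]
The two terms on the right are horizontal displacements of strands of strips, of heights $h$ and $h/2$. Therefore, for a horizontal strip $\Sigma$ of one of these heights, there are on average $cG$ strands per length $s$ whose horizontal displacement has absolute value in $[s/(4n_0),s]$.

Rescale space by $s$ and divide the mean counting measure of the pairs (start, end) of strands of $\Sigma$ by $G$. By the covering argument, a subsequence converges vaguely to a measure $\nu$ on pairs of distinct points of $\partial\Sigma$. The measure $\nu$ is invariant under horizontal translations.

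\emph{Step 2: switching.} We claim that if $(x,y)$ and $(x',y')$ are in the support of $\nu$, and $x,y$ separate $x'$ from $y'$ in $\partial\Sigma$, then $(x,y')$ is in the support.

Take small disjoint intervals $I,J,J'$ around $x,y,y'$, and intervals $I'\subset I''$ centered at $x'$ with $|I''|=2|I'|$. Translation invariance gives $\nu(I\times\{x'\})=0$, so we may assume $\nu(I\times I'')<\nu(I\times J)/8$. Replace $\Sigma$ by a very long rectangle and consider the walk on the trace of all its strands. Let $\Phi(I,J)$ be the flux from $I$ to $J$. By Lemma \ref{lem:walk} it is a conditional mean of the number of strands from $I$ to $J$. By Lemma \ref{lem:conc}, $\Phi(I,J)/G\to\nu(I\times J)$ in probability, and likewise for the other pairs.

Let $u$ and $v$ be the probabilities that the walk ends in $J'$ and in $I''$. Put $\lambda=2\Phi(I,J')/\Phi(I,J)$. By optional stopping, the flux from $I$ that meets $\{u>\lambda\}$ is at most $\Phi(I,J)/2$. The flux from $I$ that meets $\{v>\frac12\}$ is at most $2\Phi(I,I'')$, which is less than $\Phi(I,J)/4$ with probability tending to one. So there is a path from $I$ to $J$ on which $u\le\lambda$ and $1-v\ge\frac12$. By planarity, every walk from $I'$ to $J'$ enters a vertex of this path. At that time $u\le\lambda/p_*$ and $1-v\ge p_*/2$, by \eqref{eq:vertex}. Hence
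\[
\Phi(I,J)\,\Phi(I',J')\le4p_*^{-2}\,\Phi(I,J')\,\Phi\big(I',(I'')^c\big).
\]
The last factor has mean $O(G)$. Thus $\nu(I\times J')>0$, as claimed.

\emph{Step 3.} By Step 1 and symmetry, the support contains a pair going from abscissa $0$ on the bottom line to an abscissa $\delta\ne0$. If this pair ends on the bottom line, switch it with its translate by $\delta/2$. If it ends on the top line, switch it with the pair going from $\delta/2$ on the top to $3\delta/2$ on the bottom. That pair is in the support by reflection and time reversal. In both cases we get a pair from $0$ to $3\delta/2$ on the bottom line. By iteration the support contains arbitrarily large displacements, which contradicts our assumption.
\end{proof}

Now let $2^8s$ be good and $z\in s\Z^2$. Put $B=B(z,8s)$ and $B'=B(z,4s)$. Cut $B$ into horizontal rectangles of width $s/8$, and also into vertical ones. Those that meet the interior of $B'$ but not that of $B(z,s/8)$ are called \emph{lanes}. Let $\mathcal B$ be the event that more than $C_1G$ strands of $B$ enter $B'$, or that some lane is crossed lengthwise in some direction by fewer than $c_1G$ strands. By Lemmas \ref{lem:tube} and \ref{lem:conc}, we can choose the constants so that $\Prob[\mathcal B]\le e^{-cG}$.

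A \emph{history} $\cH$ is a finite family of non-overlapping pieces on whose presence we condition. Consecutive pieces are merged, and the first edges of the resulting pieces are called \emph{tails}. Let $\delta$ be the probability, given $\cH$, that $\mathcal B$ occurs or that $\cH$ overlaps more than $\sqrt G$ of the strands of $B$ that enter $B'$.

\begin{prop}\label{prop:harnack}
Let $e\in B(z,3s)$ be the last edge of a piece of $\cH$. Continue the trajectory from $e$ until it leaves $B$ or reaches a tail. Given $\cH$, the following hold.
\begin{enumerate}[(a)]
\item It stops at a given tail at distance at least $s$ from $e$ with probability at most $C/G+C\delta$.
\item It reaches a tail or a given end of a given lane with probability at least $c-C\delta$.
\item If $\cH$ is a single piece in $B(z,3s)$, it reaches the tail with probability at least $c/G-C\delta$.
\item Let $r\le s/8$ and $N=N(z;r,8s)$, and assume $\E N\ge G^{3/4}$. It reaches a tail or enters $B(z,r)$ with probability at least $c\,\E N/G-C\delta-C\Prob[N<\E N/2\mid\cH]$.
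\end{enumerate}
\end{prop}
\begin{proof}
Follow each strand of $B$ that does not begin along $\cH$ until it enters $B'$, leaves $B$ or reaches a tail. The edges at which these strands enter $B'$ are called \emph{helpers}. Let $\Gamma$ consist of the continuations from $e$ and from the helpers. They stop on leaving $B$ or at a tail, and in case (d) also on entering $B(z,r)$. This family is reroutable.

Call the trace \emph{regular} if there are at most $C_1G$ helpers and the following holds for each lane and each direction. The flux from the helpers on the near side of $B'$, of walks whose loop erasure stays in the lane and reaches its far end, is at least $c_1G/4$. Outside the event defining $\delta$, at least $c_1G/2$ pieces of $\Gamma$ run along the lane in this way. By Lemma \ref{lem:walk} and Markov's inequality, that event has conditional probability at least $\frac12$ given an irregular trace. So the trace is irregular with probability at most $2\delta$. Fix a regular trace. Note that a path in $B'$ of diameter at least $s-2$ crosses some lane from one long side to the other.

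For (a), let $u$ be the probability that the walk stops at the given tail. The sum of $u$ over the sources is at most $1$. If $u(e)>0$, there is a path from $e$ to the tail on which $u\ge u(e)$, and it crosses a lane inside $B'$. All loop erasures along that lane meet this path. By \eqref{eq:vertex} and optional stopping, $1\ge(c_1G/4)p_*u(e)$.

For the lower bounds, let $u$ be the probability of stopping in the target set, tails included. We may assume $u(e)<1$. A vertex is \emph{$\lambda$-low} if $u\le\lambda$ on every edge along which $\Gamma$ enters it. Suppose that a path of $\lambda$-low vertices crosses a lane inside $B'$. Put $C_2=8C_1/c_1$. The flux from the helpers of walks that meet $\{u\le\lambda\}$ and later $\{u>C_2\lambda\}$ is at most $c_1G/8$. So in each direction some loop erasure along the lane has $u\le C_2\lambda$ after meeting the low path. Hence the lane contains a path of $(C_2\lambda/p_*)$-low vertices that joins its two ends.

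There is a path from $e$ to $\partial B$ on which $u\le u(e)$, and it crosses a lane inside $B'$. Apply the preceding step to that lane, then to all perpendicular lanes, and then to all parallel ones. We find that every lane contains a path of $Cu(e)$-low vertices joining its ends. Let $N^*$ count the pieces of $\Gamma$ that go from a helper to a target edge on the other side of some lane. Optional stopping gives $\E[N^*\mid\cT]\le CGu(e)$. The probability in question is therefore at least
\[
(c/G)\,\E[\min(N^*,C_1G)\mid\cH]-C\delta .
\]
Outside the exceptional events, $N^*\ge c_1G/2$ in case (b) and $N^*\ge\E N/3$ in case (d). In case (c), follow the trajectory backwards from the tail. Either it reaches $e$ inside $B$, which is the desired event, or $N^*=1$. The proposition follows.
\end{proof}

Next we check that the histories we shall meet have small $\delta$. Put $k=\lfloor G^{0.01}\rfloor$, and call a quantity \emph{negligible} if it is at most $\exp(-G^{0.005})$. Let $\Lambda$ be a square whose side $L$ is a scale, and let $r\le L$ be a scale. Let $\mathcal A$ be the family of annuli $A(z,t)$ that meet $\Lambda$, where $t\in[r,4L]$ is a scale and $z\in\frac t4\Z^2$. A piece is \emph{tame} if it contains at most $k^2$ passages of each annulus in $\mathcal A$. A history made of at most $G^{0.1}$ tame pieces overlaps at most $G^{0.1}(k^2+2)\le\sqrt G$ of the strands in the definition of $\delta$, for any scale $s\in[r,L]$.

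\begin{lemma}\label{lem:tame}
Suppose that $2^8s$ is good for all scales $s\in[r,L]$, and that $n=\log_2(2L/r)\le G^{0.002}$.
\begin{enumerate}[(i)]
\item Outside an event of probability at most $e^{-k}$, all pieces in $\Lambda$ are tame, and each annulus in $\mathcal A$ has at most $k^3$ passages that lie on closed trajectories contained in $\Lambda$.
\item For each annulus in $\mathcal A$, the mean number of such passages is at most $Cn$. The mean number of pairs of its passages that lie on a common strand of $\Lambda$ is at most $CnG$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $A(z,s)\in\mathcal A$ and condition on $j\le k$ of its passages, all tame. Continue them one after another. Stop each continuation when it reaches a tail, leaves $\Lambda$, or is about to cease being tame.

Suppose that a continuation stops at a prescribed tail $y$. Let $t\in[s,L]$ be the largest scale such that it is at some time at distance at least $t$ from $y$. After the first such time it stays within distance $2t$ of $y$. Apply Proposition \ref{prop:harnack}(a) at that time and sum over $t$. This bounds the conditional probability of stopping at $y$ by $Cn/G$, plus conditional probabilities of events $\mathcal B$. After summing over the choices of passages, the latter terms total at most $Ckn\,\E[N(z;s,2s)^j;\bigcup\mathcal B]$. The union contains at most $C4^n$ events, so this is at most $e^{-cG}$ by Lemma \ref{lem:conc}. The mean number of $j$-tuples of passages is at most $(CG)^j$. We get the following bounds, where all connections are required to be tame.

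First, the mean number of $j$-tuples in which each passage but the last leads to the next one is at most $CG(Cn)^{j-1}$. A minimal piece that is not tame gives at least $\binom{k^2}{k}\ge k^k$ such $k$-tuples for some annulus. Second, the mean number of $j$-tuples in which each passage leads back to itself is at most $(Cn)^j$. If all pieces are tame and more than $k^3$ passages lie on closed trajectories, there are at least $k!$ such $k$-tuples. Markov's inequality and a union bound over the at most $C4^n$ annuli give (i). The cases $j=1,2$ then give (ii).
\end{proof}

\begin{rem}\label{rem:errors}
Each history below begins with a crossing of an annulus. Outside a negligible event $\mathcal E$, it consists of at most $G^{0.1}$ tame pieces. We include in $\mathcal E$ the relevant events $\mathcal B$ and $\{N<\E N/2\}$. The error terms in Proposition \ref{prop:harnack} are then at most $C\Prob[\mathcal E\mid\cH]$. Their contribution to any mean number of pieces is negligible, as in the last proof. We omit them from now on.
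\end{rem}

We can also \emph{steer} a trajectory. Let $z_0,\dots,z_J$ be a nearest-neighbor path in $z_0+8s\Z^2$ such that no box $B(z_i,8s)$ contains a tail. By Proposition \ref{prop:harnack}(b), with probability at least $c^J$ a trajectory in $B(z_0,3s)$ moves, for each $i$, from near $z_i$ to near $z_{i+1}$ inside $B(z_i,8s)$. Thus it follows any prescribed curve of length $O(s)$ away from the tails, within distance $20s$, with probability bounded below.

\begin{lemma}\label{lem:up}
There is $K_+$, depending only on $K$ and $p$, such that the following hold for large $G$. If $s$ is $(G,K)$-good, then $s/2$ and $2s$ are $(G,K_+)$-good. If $q(s)\ge G/K$ and $\ba(s)\le KG$, then $s$ is $(G,K_+)$-good.
\end{lemma}
\begin{proof}
For the first assertion we only need $a(2s)\ge cG$. There are on average at least $cG$ outward crossings of $A(0,2^{-20}s)$. Steer each of them away from the origin to distance $100s$, using the scale $2^{-30}s$. Tameness follows from Lemma \ref{lem:tame} in boundedly many squares of side $2^{-16}s$. The resulting pieces do not return to the inner box, so they do not overlap. The covering argument gives the bound.

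Under the second hypothesis, the terms with $t\le\theta s$ in Lemma \ref{lem:aq} total at most $C\theta^{1/2}KG$. So $a(t)\ge cG$ for some scale $t\in[cs,s]$, and the first assertion applies.
\end{proof}

\section{Weak localization}\label{sec:wl}
Let $r=2^{-m}\ell$ and $L=2^M\ell$ be scales, with $10\le m\le2\log^2G$ and $20\le M\le G^{0.001}$. We assume the following.
\begin{enumerate}[(H1)]
\item All scales in $[r,\ell]$ are $(G,K)$-good, and all scales in $[\ell,L]$ are $(G,K')$-good.
\item At least $m'$ scales $s\in[r,\ell/4]$ satisfy $\ba(s)\le K_0a(s)$.
\end{enumerate}
The dependence of the constants matters here. Apart from $p$, the constants $c_0,C_0$ depend only on $K_0$, the constants $c,C$ only on $K$, and $c',C'$ on $K$ and $K'$. We take $G$ large in terms of $K_0,K,K'$.

\begin{prop}\label{prop:wl}
There is $c_0>0$ such that, if $\varepsilon=e^{-c_0m'}\le\frac16$, then
\begin{equation}\label{eq:wl}
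|q(L)-D+\Theta(L)|\le C_0\varepsilon D+Cm^C(1+G\ell/L).
\end{equation}
Here $D$ does not depend on $L$, and
\begin{equation}\label{eq:DTheta}
cGm^{-2}\le D\le CGm^2,\qquad c'Mm^{-2}\le\Theta(L)\le C'(M+m)m^2\log^4G .
\end{equation}
\end{prop}

The rest of this section proves the proposition. By Lemma \ref{lem:up}, (H1) extends to any bounded number of further scales. So Lemma \ref{lem:tame} applies to $\Lambda=[0,L]^2$. It also applies to squares of side $O(\ell)$, with constants that depend only on $K$.

Tile the plane by the \emph{cells} $B(z,\ell)$, $z\in(\ell,\ell)+2\ell\Z^2$. The \emph{core} of a cell is $B(z,r)$. A \emph{visit} to $z$ is a strand of the cell that enters the core. Let $Q$ be a square made of cells. Cut the visits out of the strands of $Q$, and out of those closed trajectories in $Q$ that contain a visit. The remaining pieces, possibly single edges, are the \emph{wires} of $Q$. For a wire $w$, let $x^-(w)$ be the center of the cell of the preceding visit, or the starting point on $\partial Q$ if there is no such visit. Define $x^+(w)$ in the same way from the other end, and put $\Delta(w)=x^+(w)-x^-(w)$. Wires are those of $\Lambda$ unless another square is named. Visits and wires on closed trajectories contained in $\Lambda$ are \emph{lost}. The others \emph{survive}.

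To each edge entering a cell of $Q$ we attach a decision tree. It follows the strand of the cell and, if this is a visit, goes on until the next visit enters its core or the trajectory leaves $Q$. Each vertex is read by at most four of these trees, so Lemma \ref{lem:conc} applies to sums over visits.

\begin{cla}\label{cla:wires}
\begin{enumerate}[(i)]
\item For $\ell/2\le R\le4\ell$ we have $cG/m\le\E N(z;r,R)\le CG$. In particular this holds for the mean number $d$ of visits to a cell.
\item Consider the wires of $Q$ that start from a given cell, or from a given segment of $\partial Q$ of length $\ell$. For $1\le t\le G^{0.01}$, the mean number that reach distance $t\ell$ is at most $CGe^{-ct/m}$, up to a negligible term.
\item For adjacent cells with centers $z,z'$, on average at least $cG/m^2$ visits to $z$ are followed by a visit to $z'$ along a wire that stays in the two cells.
\end{enumerate}
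\end{cla}
\begin{proof}
Let $Y(\gamma)$ count the passages of $A(z,r)$ on a strand $\gamma$ of $B(z,4\ell)$. Lemma \ref{lem:tame}(ii) gives $\E\sum Y\ge a(r)-Cm$ and $\E\sum Y^2\le CmG$. The lower bound in (i) follows by Cauchy--Schwarz. The upper bound holds because $\E N(z;r,R)\le a(\ell/4)$.

For (ii), on average at most $CG$ of these wires reach distance $\ell$. From then on, apply Proposition \ref{prop:harnack}(d) repeatedly, with $s=\ell/2$ and the nearest cell center. Each attempt moves at most $5\ell$ and succeeds with probability at least $c/m$. If it reaches a core or the tail, the wire has ended.

For (iii), wait until the visit first leaves $B(z,\ell/2)$ after entering the core. Steer it inside the two cells, avoiding the cores and the tail, to distance about $\ell/8$ from $z'$. Then apply Proposition \ref{prop:harnack}(d) in $B(z',\ell/2)$.
\end{proof}

We define $D$ in the whole plane by
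\[
(2\ell)^2D=\E\sum|z'-z|^2 .
\]
The sum is over the visits to a fixed $z$ for which the next visit is reached without leaving $B(z,G^{0.01}\ell)$, and $z'$ is the center of the cell of that next visit. We also put $\Theta(L)=L^{-2}\,\E\sum_{w\text{ lost}}|\Delta(w)|^2$.

Prolong a wire that starts on $\partial Q$ up to the core of the next visit, if there is one. Then $|\Delta|$ is at most a constant times its diameter. Use the covering argument for diameters below $\ell$ and Claim \ref{cla:wires}(ii) for larger ones. For $Q\subset\Lambda$ of side $t$ we get
\begin{equation}\label{eq:entr}
\E\sum_{w\text{ starting on }\partial Q}|\Delta(w)|^2\le Cm^CG\ell t .
\end{equation}
By Claim \ref{cla:wires}(ii), the effect of $\partial\Lambda$ on the wires from a cell decays exponentially on the length $m\ell$. Hence
\begin{equation}\label{eq:total}
\E\sum_{w\text{ surviving}}|\Delta(w)|^2=(D-\Theta(L))L^2+O(m^CG\ell L).
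\end{equation}

\begin{cla}
The bounds \eqref{eq:DTheta} hold.
\end{cla}
\begin{proof}
The bounds on $D$ follow from Claim \ref{cla:wires}. By Lemma \ref{lem:tame}(ii), a cell has on average at most $C'(M+m)$ lost visits. Wires that reach distance $m\ell\log^2G$ contribute $o(1)$ to $\Theta$. This gives the upper bound on $\Theta$.

For the lower bound, take $z\in[L/4,3L/4]^2$ and a piece as in Claim \ref{cla:wires}(iii). Let $s_i=2^{10i}\ell\le L/64$ with $i\ge1$, and let $z_i\in s_i\Z^2$ be nearest to $z$. Continue the piece in the boxes $B(z_i,8s_i)\subset\Lambda$, in turn. By Proposition \ref{prop:harnack}(c), it closes in each box with conditional probability at least $c'/G$. So it is lost with probability at least $c'M/G$. Multiplying by $cG/m^2$ gives the bound.
\end{proof}

For a visit to $z$ and a scale $s\in[r,\ell]$, let $e_s$ be its first edge that leaves $B(z,s)$ after the core has been entered. The piece from $e_s$ to $e_{2s}$ is its \emph{stage $s$}. Let $\Gamma$ be the family of strands of $\Lambda$. Let $V$ be the set of vertices passed twice by the stages $s$ of the surviving visits to $z$, for some common $z$ and $s$. A modification on $V$ that creates no cycle only reroutes these stages within each pair $(z,s)$. So $\Gamma$ is reroutable, and its trace $\cT$ determines the surviving wires.

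The walk follows the wires deterministically. It passes from the surviving wires that enter $z$ to those that leave $z$ by a matrix $P_z$. This matrix is a product of doubly stochastic matrices, one for each stage.

\begin{cla}\label{cla:mix}
Outside a negligible event, every $P_z$ has norm at most $\varepsilon$ on vectors of mean zero.
\end{cla}
\begin{proof}
It suffices to show that the matrix $P$ of a stage $s$ as in (H2) has norm at most $1-c_0$ on such vectors. Such a scale is $(a(s),K_0)$-good. For each starting edge $e_s$, fix three thin spiral tubes that cross $B(z,7s/4)\setminus B(z,5s/4)$ with $0$, $4$ and $8$ turns. By steering, the stage stays in any one of them with conditional probability at least $c_0$. By Lemma \ref{lem:conc}, outside an event $\mathcal B_1$ of probability at most $e^{-\sqrt G}$, there are at most $2d$ visits and at least $c_0d/4$ stages of each type.

Let $S$ be a fixed set of at most $k^3$ edges entering the cell. The stages $s$ of the visits that do not start in $S$ form a reroutable family. Call $S$ \emph{bad} if this family has more than $2d$ sources, or if for some type the flux of walks with loop erasure in the tube is below $c_0d/10$. By Lemma \ref{lem:walk}, $\mathcal B_1$ then has probability at least $\frac12$ given the trace of the family. So the probability that some set of starting edges of visits is bad is at most
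\[
2\,\E\big[(1+N(z;r,\ell))^{k^3};\mathcal B_1\big]\le e^{-\sqrt G/4}.
\]
By Lemma \ref{lem:tame}(i), we may now take for $S$ the starting edges of the lost visits.

Let $f$ be a function of mean zero on the sinks, and let $u$ be its harmonic extension. Let $u^+$ and $u^-$ be the maximum and minimum of $u$ over the sources. There are paths from sources to sinks with $u\ge u^+$ and with $u\le u^-$. Two disjoint crossings of an annulus differ by at most one turn. So there is a type whose loop erasures all meet both paths.

Let $\sigma^2(e)$ be the variance of the increment of $u$ in one step from $e$. If $e'$ is a possible successor of $e$, then $p_*|u(e')-u(e)|^2\le\sigma^2(e)$. A walk $X$ that meets both paths therefore satisfies
\[
u^+-u^-\le\max_{i,j}|u(X_i)-u(X_j)|+2\Big(p_*^{-1}\sum_i\sigma^2(X_i)\Big)^{1/2}.
\]
Square, use Doob's inequality, and sum over the sources. This gives $d(u^+-u^-)^2\le C_0(\|f\|^2-\|Pf\|^2)$. Since $\|Pf\|^2\le2d(u^+-u^-)^2$, the claim follows.
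\end{proof}

Let $\mathcal G$ be the event that the conclusions of Lemma \ref{lem:tame}(i) and Claim \ref{cla:mix} hold, that no wire reaches distance $G^{0.01}\ell$, and that each count in Claim \ref{cla:wires}(iii) with $z\in\Lambda$ is at least half its mean. Its complement is negligible.

Let $\phi$ be an $\R^2$-valued function on the cell centers in $\Lambda$, extended by zero to $\partial\Lambda$ and outside. Put $\nabla\phi(w)=\phi(x^+(w))-\phi(x^-(w))$, and let $\|\cdot\|$ be the $\ell^2$ norm over the surviving wires. Let $\beta$ be the least number such that, for all $\phi$ and both signs,
\[
\Big|\sum_{w\text{ surviving}}\phi(x^\pm(w))\cdot\Delta(w)\Big|\le\beta\|\nabla\phi\|.
\]

\begin{cla}\label{cla:energy}
Let $W=\E[\sum_{\gamma\in\Gamma}|\mathrm{end}(\gamma)-\mathrm{start}(\gamma)|^2\mid\cT]$. On $\mathcal G$ we have
\[
\big|W-\|\Delta\|^2\big|\le C_0\big(\beta^2+\varepsilon\|\Delta\|^2\big).
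\]
\end{cla}
\begin{proof}
Let $h(w)$ be the mean exit point from $\Lambda$ of the walk started on $w$. Let $g(z)$ be the average of $h$ over the surviving wires that leave $z$. Put $g(x)=x$ on $\partial\Lambda$ and $\phi(x)=g(x)-x$. Set $f=h-g(x^-)$ and $\eta=h-g(x^+)$, so that $f=\Delta+\nabla\phi+\eta$.

The function $f$ sums to zero over the wires that leave a cell. The function $\eta$ sums to zero over the wires that enter a cell, and it vanishes on wires that end on $\partial\Lambda$. Claim \ref{cla:mix} gives $\|\eta\|\le\varepsilon\|f\|$. The sum over the sources of the variance of the exit point is
\[
\sum_{\text{sinks}}|h|^2-\sum_{\text{sources}}|h|^2=\sum_z\Big(\sum_{x^-=z}|f|^2-\sum_{x^+=z}|\eta|^2\Big).
\]
By Lemma \ref{lem:walk}, it follows that
\begin{equation}\label{eq:W}
W=\|f\|^2-\|\eta\|^2=\|\Delta+\nabla\phi\|^2+2\langle\Delta+\nabla\phi,\eta\rangle .
\end{equation}
Equally many wires enter and leave each cell, and $\sum\phi(x^+)\cdot\eta=0$. Hence
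\[
0=\sum\phi(x^-)\cdot f=\sum\phi(x^-)\cdot\Delta-\tfrac12\|\nabla\phi\|^2-\langle\nabla\phi,\eta\rangle .
\]
This gives $\|\nabla\phi\|\le2\beta+2\varepsilon\|f\|$, and then $\|f\|\le2\|\Delta\|+4\beta$. Also $|\langle\Delta,\nabla\phi\rangle|\le2\beta\|\nabla\phi\|$. Insert these bounds in \eqref{eq:W}.
\end{proof}

The last claim uses the fixed orientation of the lattice in an essential way.

\begin{cla}\label{cla:drift}
We have $\E[\beta^2;\mathcal G]\le Cm^C(L^2+G\ell L)$.
\end{cla}
\begin{proof}
Let $\|\phi\|_*^2$ be the sum of $|\phi(z)-\phi(z')|^2$ over adjacent cell centers. On $\mathcal G$ we have $\|\nabla\phi\|^2\ge cGm^{-2}\|\phi\|_*^2$. For a function $b$ on the cell centers in $\Lambda$, let $\|b\|_{-1}$ be the norm dual to $\|\cdot\|_*$, and write $b(Q)=\sum_{z\in Q}b(z)$. The multiscale Poincar\'e inequality (cf.\ \cite{AKM}) states that
\begin{equation}\label{eq:multi}
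\|b\|_{-1}\le C\sum_{2\ell\le t\le L}\Big(\sum_{Q\text{ of side }t}|b(Q)|^2\Big)^{1/2},
\end{equation}
where $Q$ runs over the dyadic subsquares of $\Lambda$. Indeed, write $\phi$ as a telescoping sum of the differences between its averages on $Q$ and on the parent of $Q$. In two dimensions, the squares of these differences at one level sum to at most $C\|\phi\|_*^2$. The average on $\Lambda$ is at most $C\|\phi\|_*$.

The sum of $\Delta$ over the surviving wires with $x^-=z$ is $b(z)-b'(z)$, where $b$ includes all wires and $b'$ only the lost ones. We treat $b-\E b$, $\E b$ and $b'$ separately.

The sum of $\Delta$ over \emph{all} wires of $Q$ telescopes. It equals the sum of the exit points of $Q$ minus the sum of its entrance points, and so it is deterministic. Thus, up to a constant, $b(Q)$ consists of two terms. One is minus the sum of $\Delta$ over the wires of $Q$ that start on $\partial Q$. The other is the sum, over the visits in $Q$, of the difference between $\Delta$ for the next wire of $\Lambda$ and $\Delta$ for the next wire of $Q$. This difference vanishes unless the wire reaches $\partial Q$. Lemma \ref{lem:conc}, \eqref{eq:entr} and Claim \ref{cla:wires}(ii) give $\Var b(Q)\le Cm^CG\ell t$. By \eqref{eq:multi},
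\[
\E\|b-\E b\|_{-1}^2\le Cm^CGL^2 .
\]

By the rotation symmetry about $z$ and Claim \ref{cla:wires}(ii),
\[
|\E b(z)|\le Cm^CG\ell\, e^{-c\operatorname{dist}(z,\partial\Lambda)/(m\ell)},
\]
up to a negligible multiple of $\ell$. Sum the increments of $\phi$ along the row or column that joins $z$ to the nearest side, and use Cauchy--Schwarz. This gives $\|\E b\|_{-1}^2\le Cm^CG^2\ell L$.

For $b'(Q)$ we work on $\mathcal G$ and put $\lambda=G^{0.01}$. Closed trajectories inside $Q$ contribute zero. A strand of $Q$ that contains lost visits contributes its displacement plus $O(\lambda\ell)$. Its last visit is within distance $C\lambda\ell$ of $\partial Q$, so there are at most $Ck^3\lambda t/\ell$ such strands. By covering $\partial Q$, at most $Ck^3t/s$ of them have displacement of order $s$, for each scale $s\ge\ell$. Hence $|b'(Q)|\le Ck^3(\lambda^2+M)t$, and \eqref{eq:multi} gives $\|b'\|_{-1}\le G^{0.1}L$.

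The same bounds hold with $x^+$ in place of $x^-$, by reflection and time reversal. Dividing their squares by $cGm^{-2}$ proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wl}]
We have $\E W=q(L)L^2$. By Lemma \ref{lem:conc}, the second moments of $W/L^2$ and $\|\Delta\|^2/L^2$ are polynomial in $G$, so the complement of $\mathcal G$ contributes $o(1)$ to their means. Now combine \eqref{eq:total} with Claims \ref{cla:energy} and \ref{cla:drift}.
\end{proof}

\section{Proof of Theorem \ref{thm:cond}}\label{sec:cond}
We have $2^{-1/2}\ba(s/2)\le\ba(s)\le C\ba(s/2)$. The first inequality is an equality unless $\ba(s)=a(s)$. Therefore, if $\ba(\ell)\ge\theta\,\ba(2^{-m}\ell)$, then
\begin{equation}\label{eq:regular}
\#\{\text{scales }s\in[2^{-m}\ell,\ell/4]:\ba(s)=a(s)\}\ge cm-C(\theta).
\end{equation}
We apply Proposition \ref{prop:wl} twice. The first application shows that a large conductance cannot grow quickly.

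\begin{cla}\label{cla:plateau}
There are $m_0$ and $K'$ with the following property. If $G=\ba(\ell)$ is large and $\ba(\ell)\ge\ba(2^{-m_0}\ell)$, then $\ba(2^M\ell)\le K'G$ for $0\le M\le G^{0.001}$.
\end{cla}
\begin{proof}
Take $K_0=1$ and $m=m_0$. By \eqref{eq:regular}, we can fix $m_0$ so that (H2) holds with $\varepsilon\le\frac16$ and $C_0\varepsilon\le\frac14$. By Lemma \ref{lem:up}, all scales in $[2^{-m_0}\ell,\ell]$ are $(G,K)$-good for a constant $K$. Thus $cG\le D\le CG$. The constants in \eqref{eq:wl} do not depend on $K'$. So there is $M_0$, independent of $K'$, such that
\begin{equation}\label{eq:plateau}
D/2\le q(2^M\ell)\le2D
\end{equation}
whenever $M_0\le M\le G^{0.001}$, (H1) holds, and $G$ is large in terms of $K'$.

By Lemma \ref{lem:up}, the scales from $\ell$ to $2^{M_0}\ell$ are $(G,K_1)$-good for a constant $K_1$. Suppose that \eqref{eq:plateau} holds for all exponents from $M_0$ to $M$. Then $\ba(2^M\ell)\le CG$ by Lemma \ref{lem:aq}. By Lemma \ref{lem:up}, $2^{M+1}\ell$ is $(G,K_2)$-good, where $K_2$ depends on neither $M$ nor $K'$. The claim follows by induction with $K'=\max(K_1,K_2)$.
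\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cond}]
By the covering argument and Lemma \ref{lem:aq}, it suffices to show that $q$ is bounded. Suppose that it is not. Choose a scale $L$ such that $G=q(L)$ is large and $q(s)\le G$ for all $s\le L$. Then $\ba(s)\le CG$ for $s\le L$, and $\ba(L)\ge cG$. Let $n=\lfloor G^{0.0005}\rfloor$.

We first show that $\ba(s)>\theta G$ for all scales $s\in[2^{-2n}L,L]$, if $\theta$ is a small constant. In particular $2^{-2n}L$ is a scale. Otherwise, let $s_0$ be the largest scale in this range with $\ba(s_0)\le\theta G$, and put $\ell=2^{m_0}s_0$. For small $\theta$ we have $\ell<L$ and $\theta G<\ba(\ell)\le C^{m_0}\theta G$. Claim \ref{cla:plateau} gives $\ba(L)\le K'C^{m_0}\theta G$, which is false for small $\theta$.

By \eqref{eq:regular} and Lemma \ref{lem:up}, all scales in $[2^{-n}L,L]$ are now $(G,K)$-good for a constant $K$. Take $r=2^{-n}L$, $m=\lceil\log^2G\rceil$ and $\ell=2^mr$. Then (H2) holds with $K_0=K^2$ and $m'=m-1$, so $\varepsilon D=o(1)$. Apply Proposition \ref{prop:wl} at $L$ and at $L_1=2^m\ell$. The number $D$ is the same in both cases, and we obtain
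\[
q(L)-q(L_1)\le\Theta(L_1)-\Theta(L)+(\log G)^C\le-c\,n/\log^4G+(\log G)^C<0 .
\]
This contradicts the choice of $L$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
\begin{proof}[Proof of Theorem \ref{thm:main}]
In this proof, $k$ denotes the largest integer for which there are scales $r_n,R_n$ with
\[
r_n\to\infty,\qquad R_n/r_n\to\infty,\qquad\Prob[N(0;r_n,R_n)\ge k]\to1 .
\]
It is finite by Theorem \ref{thm:cond}. By maximality, there are $c>0$ and a scale $s_0$ such that $\Prob[N(0;r,s_0r)>k]\le1-c$ for all scales $r\ge s_0$. Disjoint annuli are independent, and $N$ can only increase on passing to a subannulus. Hence
\begin{equation}\label{eq:kplus}
\Prob[N(z;r,R)>k]\le C(r/R)^c\qquad(z\in2\Z^2,\ 1\le r<R).
\end{equation}
It remains to show that $k=0$. Suppose that $k\ge1$.

We omit the index $n$. Choose scales $r\ll r'\ll\rho\ll R'\ll R$, where each ratio tends to infinity. For a fixed $x\in\R^2$, let $\hat x\in2\Z^2$ be nearest to $\rho x$, and put $D_x=B(\hat x,r)$. Let $\Lambda=B(0,R/2)$. For any fixed finite set of points $x$, with probability tending to one,
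\[
N(0;R',R/2)\le k,\qquad N(\hat x;r,R)\ge k,\qquad N(\hat x;r,r')\le k .
\]
On this event exactly $k$ strands of $\Lambda$ enter $B(0,R')$. We call them the \emph{long strands}. Each of them enters every $D_x$, and they account for all crossings of $B(\hat x,r')\setminus D_x$. In particular, a long strand does not return to $D_x$ after going from $D_x$ to another of these boxes. So each long strand orders the points.

Let $j_{xy}$ be the number of long strands that meet $x$ before $y$. Let $n_{xyz}$ be the number that meet three points in the order $x,y,z$. Let $\mu_z(x,y)=n_{xzy}+n_{yzx}$ be the number for which $z$ lies between $x$ and $y$. Off the above event we set these variables to zero. We call a variable \emph{rigid} if it equals a deterministic integer, which may depend on $n$, with probability tending to one.

\begin{cla}\label{cla:rigid}
For distinct $x,y,z$, the variable $\mu_z(x,y)$ is rigid.
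\end{cla}
\begin{proof}
Let $T_\infty,T_x,T_y$ be the trees that follow all strands of $\Lambda\setminus(D_x\cup D_y)$ starting on $\partial\Lambda$, $\partial D_x$ and $\partial D_y$, respectively. No vertex is read by all three. By Lemma \ref{lem:three}, a bounded integer variable is rigid if each of these trees computes it with probability tending to one.

The variable $j_{xy}$ is the number of these strands from $\partial\Lambda$ to $D_x$. It is also the number from $D_x$ to $D_y$, and the number from $D_y$ to $\partial\Lambda$. So it is rigid, for every pair of points. Hence
\[
n_{xyz}-n_{zyx}=j_{xy}+j_{yz}-k
\]
is rigid, and so are the similar differences for the other orders.

By counting its strands that meet $D_z$, the tree $T_\infty$ computes $n_{zxy}$ and $n_{zyx}$. Likewise $T_x$ computes $n_{xzy}$ and $n_{yxz}$, and $T_y$ computes $n_{yzx}$ and $n_{xyz}$. Using the rigid differences, each tree therefore computes two of the three numbers $\mu_x(y,z)$, $\mu_y(x,z)$, $\mu_z(x,y)$. Their sum is $k$, so each tree computes all three.
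\end{proof}

\begin{cla}\label{cla:zero}
For distinct $x,y,z$, we have $\mu_z(x,y)=0$ with probability tending to one.
\end{cla}
\begin{proof}
Let $0<|y-y'|\le\theta|y-w|$. If a long strand meets $w$ between $y$ and $y'$, then an annulus around $\hat y$ whose radii have ratio $C\theta$ has at least $k+1$ inward crossings. By \eqref{eq:kplus} we can fix $\theta$ so that this has probability at most $\frac14$ for large $n$.

Thus, if $|y-y'|\le\theta\min(|y-x|,|y-z|)$, then $\mu_z(x,y)=\mu_z(x,y')$ with probability at least $\frac12-o(1)$. By Claim \ref{cla:rigid}, this probability tends to one. In the same way, $\mu_z(x,y)=0$ with probability tending to one if $|x-y|\le\theta|x-z|$. We can move $y$ this close to $x$ in finitely many steps of the first kind, along a curve that avoids $x$ and $z$. The claim follows.
\end{proof}

Finally, $\mu_x(y,z)+\mu_y(x,z)+\mu_z(x,y)=k$ with probability tending to one. This contradicts Claim \ref{cla:zero}. Hence $k=0$, and \eqref{eq:kplus} is the asserted bound. A trajectory from an edge near the origin that reaches distance $n$ gives an outward crossing of an annulus with radii $2$ and $n-2$. The other assertions follow.
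\end{proof}

\appendix
\section{Decision trees}\label{app}
We identify a node $h$ of a tree with the event that the tree reaches it. The vertex read at $h$ is denoted by $v(h)$, and we put $\chi_h=\xi_{v(h)}-p$. No tree reads a vertex twice.

\begin{proof}[Proof of Lemma \ref{lem:conc}]
Let $\mathbb Q$ be any law for $\xi$, and let $H$ be its relative entropy with respect to $\Prob$. Let $H_i$ be the corresponding relative entropy of the values read by $T_i$. Take independent uniform variables $U_i\in[0,1]$, independent of $\xi$, and run the trees in increasing order of $U_i$. For a node $h$ of $T_i$, let $F_h$ be the event that no earlier tree reads $v(h)$, and put
\[
\pi_h(t)=\E_{\mathbb Q}[\one_h\one_{F_h}\chi_h\mid U_i=t].
\]
Given $\xi\in h$ and $U_i=t$, the event $F_h$ has probability $(1-t)^j$ with $j\le3$. So $\pi_h$ is a polynomial of degree at most three, and $\pi_h(0)=\E_{\mathbb Q}[\one_h\chi_h]$. The chain rule for the combined exploration, Pinsker's inequality and Cauchy--Schwarz give
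\[
H\ge2\sum_{i}\sum_{h\in T_i}\frac1{\mathbb Q(h)}\int_0^1\pi_h(t)^2\,dt\ge c\sum_i\sum_{h\in T_i}\frac{\pi_h(0)^2}{\mathbb Q(h)}\ge c\,p(1-p)\sum_iH_i .
\]
The last step uses the chain rule for $T_i$, and the fact that the relative entropy of Bernoulli$(p')$ with respect to Bernoulli$(p)$ is at most $(p'-p)^2/(p(1-p))$. Thus $\sum H_i\le\kappa H$. For $d\mathbb Q\propto e^{\sum\varphi_i}d\Prob$, the Gibbs variational principle gives
\[
\log\E e^{\sum\varphi_i}=\sum_i\E_{\mathbb Q}\varphi_i-H\le\kappa^{-1}\sum_i(\kappa\E_{\mathbb Q}\varphi_i-H_i)\le\kappa^{-1}\sum_i\log\E e^{\kappa\varphi_i}.
\]
Apply this to $t\varphi_i$ and let $t\to0$ to get the variance bound. For indicators we get $\log\E e^{tN}\le\mu(e^{\kappa t}-1)/\kappa$ for all real $t$, and Chernoff's method gives the tail bounds.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:three}]
Let $\delta$ be the maximum in the statement. Expanding along $T_1$, write $Z=\E[Y\mid T_1]-\E Y=\sum_{h\in T_1}c_h\one_h\chi_h$. For a nonempty $J\subset\{2,3\}$, put
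\[
Z_J=\sum_{h\in T_1}c_h\one_h\one\{\text{no $T_j$ with $j\in J$ reads }v(h)\}\,\chi_h .
\]
If we run the trees indexed by $J$ and then $T_1$, the terms of this sum are martingale differences. Hence $\|Z_J\|_2\le\|Z\|_2$, and $Z_J$ is orthogonal to every function of those trees. So $|\E YZ_J|\le\delta\|Z\|_2$. No vertex is read by all three trees, so $Z=Z_{\{2\}}+Z_{\{3\}}-Z_{\{2,3\}}$. Therefore $\|Z\|_2^2=\E YZ\le3\delta\|Z\|_2$, and $\|Y-\E Y\|_2\le\delta+\|Z\|_2\le4\delta$.
\end{proof}

\end{document}
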